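\documentclass[11pt, reqno]{amsart}

\usepackage{amsmath, amssymb, amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\orb}{\mathrm{orb}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Min}{\operatorname{Min}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{On the volumes of $\pi$-dominated links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An epimorphism between the $\pi$-orbifold groups of two links is expected not to increase the simplicial volume of the $2$-fold branched cover when the source has non-zero determinant.
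We do not settle this question, but we prove the inequality up to a universal factor.
More generally, if the fundamental group of a rational homology sphere $M$ maps onto that of a closed orientable $3$-manifold $N$, then $\|N\|\le C\|M\|$ for a universal constant $C$.
We also obtain an explicit bound in terms of the twist number.
Both bounds apply to the partial knots of arbitrary symmetric unions.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
\label{sec:intro}

All $3$-manifolds are assumed to be connected and orientable.
For a closed $3$-manifold $M$, put $\vol(M)=v_3\|M\|$, where $\|M\|$ is the simplicial volume and $v_3$ is the volume of the regular ideal tetrahedron.
By geometrization and \cite{Gro82, Som81, Thu79}, this is the total volume of the hyperbolic pieces of the prime summands of $M$.

Let $L$ be a link in $S^3$ and let $\Sigma_2(L)$ be its $2$-fold branched cover.
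Killing the squares of the meridians in the link group gives the \emph{$\pi$-orbifold group} $G^\orb(L)$.
The homomorphism $\nu\colon G^\orb(L)\to\Z/2\Z$ which is non-trivial on every meridian has kernel $\pi_1(\Sigma_2(L))$.
Following Boileau, Kitano and Nozaki~\cite{BKN25b}, we say that $L$ \emph{$\pi$-dominates} $L'$, and write $L\succeq L'$, if some epimorphism $G^\orb(L)\twoheadrightarrow G^\orb(L')$ commutes with $\nu$.
We abbreviate $\vol(\Sigma_2(L))$ to $V(L)$.

Silver and Whitten~\cite{SiWh06} asked whether the Gromov invariant is monotone under epimorphisms of knot groups.
The corresponding question for $\pi$-orbifold groups is the following (compare \cite{BKN25b}).

\begin{problem}
\label{prob:volume}
Suppose that $L\succeq L'$ and $\det L\neq 0$.
Is $V(L)\ge V(L')$?
\end{problem}

The answer is yes if the epimorphism comes from a map $\Sigma_2(L)\to\Sigma_2(L')$ of non-zero degree, by Gromov's inequality~\cite{Gro82}.
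This misses a basic family of examples.
A symmetric union $\pi$-dominates its partial knot by \cite[Theorem~3.3]{Lam00}, and the associated map of branched covers has degree zero by \cite[Proposition~2.2]{BKN26}.

The closest results that we know of which do not involve the degree go back to Cooper~\cite{Coo99}.
He bounded the volume of a closed hyperbolic $3$-manifold by $\pi$ times the presentation length of its fundamental group.
Agol and Liu~\cite{AgLi12} extended this bound to hyperbolic quotients of a finitely presented group with first Betti number one.
Such estimates depend on the presentation length of the source, and this is not controlled by its volume: it is unbounded along families of Dehn fillings and of Seifert manifolds.
For restrictions on the links $\pi$-dominated by special classes, such as Montesinos links and small links, see \cite{BKN25b}.

In this paper we bound the volume of the target by the volume of the source alone.

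\begin{theorem}
\label{thm:main}
There is a constant $C$ with the following property.
Let $M$ and $N$ be closed $3$-manifolds with $b_1(M)=0$.
If there is an epimorphism $\pi_1(M)\twoheadrightarrow\pi_1(N)$, then
\[
\vol(N)\le C\vol(M).
\]
\end{theorem}

Neither manifold is required to be prime or hyperbolic, and nothing is assumed about the degree.

\begin{corollary}
\label{cor:links}
If $L\succeq L'$ and $\det L\neq0$, then $V(L')\le C\,V(L)$.
In particular, this holds for a symmetric union $L$, even or skew, and its partial knot $L'$.
\end{corollary}

Our constant comes from the thick--thin decomposition and is much larger than $1$.
Thus Corollary~\ref{cor:links} falls short of solving Problem~\ref{prob:volume}, which remains open.
The next bound is explicit.
It applies, for instance, when $t$ is the twist number of a diagram.

\begin{theorem}
\label{thm:twist}
Let $L$ be a link with $\det L\ne0$.
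Suppose that all crossings of a diagram of $L$ lie in $t\ge1$ disjoint disks, each containing a rational tangle.
Then every link $L'$ with $L\succeq L'$ satisfies
\[
V(L')\le(12t-8)\pi.
\]
\end{theorem}

The hypothesis on the determinant cannot be dropped from either statement (see Section~\ref{sec:zero}).

The idea of straightening a $2$-complex in the target and applying an isoperimetric inequality to its complement is due to Cooper~\cite{Coo99} and to Agol and Liu~\cite{AgLi12}.
Two further steps are needed here.
First, we place the whole target, with all of its prime summands, in one non-positively curved space.
There the Margulis tubes of $M$, and those Seifert pieces whose fiber survives, can be mapped without contributing any area.
Second, a Seifert piece whose fiber is killed may contribute area although it has no volume.
We remove such pieces by an induction which uses $b_1(M)=0$ again.

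%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Non-positively curved targets}
\label{sec:targets}

Fix closed aspherical $3$-manifolds $N_1,\dots,N_r$ with $\vol(N_i)>0$.
Put
\[
\Gamma=\pi_1(N_1)\ast\dots\ast\pi_1(N_r),
\]
and let $p_i\colon\Gamma\to\pi_1(N_i)$ be the projections.
We define the \emph{weight} of a homomorphism $\varphi\colon G\to\Gamma$ by
\[
w(\varphi)=\sum_{i\,:\,p_i\circ\varphi\neq1}\vol(N_i).
\]
It is unchanged when $\varphi$ is conjugated.

Let $\varepsilon>0$.
We use the following form of a theorem of Leeb~\cite{Lee95}.
Each $N_i$ has a smooth metric of non-positive sectional curvature and a compact submanifold $W_i$ such that:
\begin{itemize}
\item each component of $W_i$ is $\pi_1$-injective, and is isometric to a hyperbolic piece of $N_i$ with horoball neighborhoods of its cusps removed;
\item the volume of $W_i$ exceeds $\vol(N_i)-\varepsilon$, and $\area(\partial W_i)<\varepsilon$.
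\end{itemize}
The existence of a non-positively curved metric is \cite[Theorem~3.3]{Lee95}, and the two properties come from its construction.
The graph submanifolds receive non-positively curved metrics which are flat products near the boundary, and these may be scaled down at will.
In a cusp $ds^2+e^{-2s}h$, starting at any prescribed depth, one varies the flat metric $h$ slowly until it has the required shape.
One then replaces $e^{-s}$ by a convex function which is eventually constant.
The hyperbolic metric is changed nowhere else.

Let $Y$ be the wedge of $N_1,\dots,N_r$ at a point $y$.
Its universal cover $\widetilde Y$ is a proper CAT(0) space, made of copies of the $\widetilde N_i$ glued at points in the pattern of a tree.
The group $\Gamma$ acts on it freely and cocompactly.
We put
\[
H=\bigcup_i\Int W_i\setminus\{y\}\subset Y
\]
and denote its preimage in $\widetilde Y$ by $\widetilde H$.

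A geodesic triangle in $\widetilde Y$ is either a tripod, or the union of three segments and a geodesic triangle in a single copy of some $\widetilde N_i$.
In the second case we fill the latter triangle by the geodesic cone from a vertex to the opposite side.
In both cases the resulting set is called a \emph{filled triangle}.
It lies in the convex hull of the three vertices, and the boundary loop is null-homotopic in it.

\begin{lemma}
\label{lem:triangle}
The part of a filled triangle which lies over $\bigcup_iW_i$ has area at most $\pi$.
\end{lemma}

\begin{proof}
It suffices to treat the cone from a point $x$ to a unit speed geodesic $\gamma\colon[0,\ell]\to\widetilde N_i$.
We may assume that $x$ is not on the line extending $\gamma$.
Let $c_u$ be the unit speed geodesic from $x$ to $\gamma(u)$, let $\rho(u)$ be its length, and let $\theta(u)\in(0,\pi)$ be the angle between $c_u$ and $\gamma$ at $\gamma(u)$.

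The Jacobi field $\partial_uc_u$ is normal to $c_u$.
Let $j_u(s)$ be its norm.
The area element of the cone is $j_u(s)\,ds\,du$, and $j_u(\rho(u))=\sin\theta(u)$.
Let $\kappa$ be equal to $1$ over $W_i$ and to $0$ elsewhere.
The sectional curvatures are at most $-\kappa$, so $j_u''\ge\kappa j_u$.
Since $j_u'(0)\ge0$, we get
\[
\int_0^{\rho(u)}\kappa\,j_u\,ds\le j_u'(\rho(u)).
\]
Because $\gamma$ is a geodesic, $(\cos\theta)'=\rho''$ is the Hessian of the distance from $x$ evaluated on $\gamma'$.
This equals $j_u(\rho(u))\,j_u'(\rho(u))$.
Hence $j_u'(\rho(u))=-\theta'(u)$, and the area in question is at most $\theta(0)-\theta(\ell)\le\pi$.
\end{proof}

Every $g\in\Gamma\setminus\{1\}$ is a hyperbolic isometry of $\widetilde Y$.
The union $\Min(g)$ of its axes is closed, convex, and invariant under the centralizer of $g$.
For a non-trivial finitely generated abelian subgroup $A\subset\Gamma$, the set
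\[
\Min(A)=\bigcap_{g\in A\setminus\{1\}}\Min(g)
\]
is non-empty, convex and $A$-invariant.
See \cite[Theorems~II.6.8 and II.7.1]{BrHa99}.

\begin{lemma}
\label{lem:min}
For $g\neq1$, either $\Min(g)$ is a single line, or it is disjoint from $\widetilde H$.
\end{lemma}

\begin{proof}
Suppose that an axis of $g$ passes through a point of $\widetilde H$.
Together with any other axis, it would bound a flat strip by \cite[Theorem~II.2.13]{BrHa99}.
This is impossible, since that point has a neighborhood of curvature $-1$.
\end{proof}

The next lemma is a version of the estimates in \cite{Coo99, AgLi12}.

\begin{lemma}
\label{lem:filling}
Let $X$ be a finite connected complex with $b_1(X)=0$, and let $f\colon X\to Y$ be continuous.
Suppose that $f(X)\cap H$ is covered by the projections of $n$ filled triangles and of finitely many geodesic segments.
Then
\[
w(f_\ast)\le\pi n+2r\varepsilon.
\]
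\end{lemma}

\begin{proof}
Fix $i$ with $p_i\circ f_\ast\ne1$.
Let $f_i\colon X\to N_i$ be $f$ followed by the collapse of the other wedge summands to $y$.

We first show that every loop in $N_i\setminus f_i(X)$ is null-homotopic in $N_i$.
Otherwise there is a homotopically essential knot in $N_i$ whose exterior $E$ contains $f_i(X)$.
Since $N_i$ is irreducible and the knot does not lie in a ball, $E$ is irreducible.
A compact orientable irreducible $3$-manifold with $b_1>0$ has a locally indicable fundamental group~\cite[Theorem~6.1]{How82}.
The image of $\pi_1(X)$ in $\pi_1(E)$ is finitely generated and non-trivial, so it maps onto $\Z$.
This contradicts $b_1(X)=0$.

Let $Z_i\subset W_i$ consist of $\partial W_i$ and of those points of $W_i$ which are equal to $y$ or lie on one of the given triangles and segments.
Then $W_i\setminus Z_i$ misses $f_i(X)$.
By the preceding paragraph and $\pi_1$-injectivity, every component of $W_i\setminus Z_i$ lifts isometrically to hyperbolic space.
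In the upper half-space, the unit vector field $-z\,\partial_z$ has divergence $2$.
Pulling it back, we obtain a smooth unit vector field $\xi$ on $W_i\setminus Z_i$ with $\dv\xi=2$.

For $\delta>0$, let $u_\delta=\min\{1,\,d(\cdot,Z_i)/\delta\}$ on $W_i$.
For $\eta>0$, the Lipschitz function $\max\{u_\delta-\eta,0\}$ has compact support in $W_i\setminus Z_i$.
Applying the divergence theorem to its product with $\xi$ and letting $\eta\to0$, we find
\begin{equation}
\label{eq:divergence}
2\int_{W_i}u_\delta\le\int_{W_i}|\nabla u_\delta|\le\frac1\delta\,\operatorname{Vol}\{x\in N_i\mid d(x,Z_i)<\delta\}.
\end{equation}
The set $Z_i$ is compact and is a finite union of Lipschitz images of bounded subsets of $\R^2$.
Its Minkowski content therefore equals its $2$-dimensional Hausdorff measure $\area(Z_i)$; this is \cite[Theorem~3.2.39]{Fed69}, applied in charts.
As $\delta\to0$, the inequality \eqref{eq:divergence} gives $\operatorname{Vol}(W_i)\le\area(Z_i)$.

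Now sum over all $i$ with $p_i\circ f_\ast\neq1$.
By Lemma~\ref{lem:triangle}, the sum of the $\area(Z_i)$ is at most $\pi n+r\varepsilon$.
Since $\operatorname{Vol}(W_i)>\vol(N_i)-\varepsilon$, the lemma follows.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem~\ref{thm:main}}
\label{sec:proof}

We keep the notation of Section~\ref{sec:targets} and write $P$ for a pair of pants.

\begin{definition}
\label{def:blocks}
A \emph{block decomposition} of a closed $3$-manifold is a finite family of disjoint tori cutting it into pieces of three kinds:
\begin{itemize}
\item solid tori;
\item \emph{pants blocks}, which are copies of $P\times S^1$;
\item \emph{cell blocks}, which carry a finite cell structure such that the boundary is a subcomplex and each $2$-cell is attached along an edge path.
\end{itemize}
A $2$-cell attached along a path of length $m$ has \emph{size} $\max\{m-2,0\}$.
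The \emph{size} of the decomposition is the total size of those $2$-cells of the cell blocks which do not lie in the tori.
\end{definition}

The tori may be compressible, and the cell structures of adjacent blocks need not match.
The main point is that the following bound does not depend on the number of solid tori and pants blocks, nor on the gluing maps.

\begin{proposition}
\label{prop:blocks}
Let $M$ be a closed $3$-manifold with $b_1(M)=0$ which has a block decomposition of size $n$.
Then every homomorphism $\varphi\colon\pi_1(M)\to\Gamma$ satisfies $w(\varphi)\le\pi n$.
\end{proposition}

\begin{proof}
We use induction on the number of pants blocks.
The case in which no fiber is killed, which includes the start of the induction, is the following claim.
It is proved after the proposition.

\begin{claim}
\label{claim:alive}
If $\varphi$ is non-trivial on the fiber of every pants block, then $w(\varphi)\le\pi n$.
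\end{claim}

Suppose then that $Q=P\times S^1$ is a pants block whose fiber $h$ is killed by $\varphi$.
Let $T_1,T_2,T_3$ be its boundary tori, and let $c_j\subset T_j$ be the boundary curves of $P\times\{\ast\}$, oriented so that $c_1c_2c_3=1$.

Since $b_1(M)=0$, every torus in $M$ separates.
So $M\setminus\Int Q$ has three components $A_1,A_2,A_3$ with $\partial A_j=T_j$.
Let $n_j$ be the total size of the cell blocks in $A_j$, so that $n=n_1+n_2+n_3$.
The Mayer--Vietoris sequence gives $b_1(A_j)=1$.
Hence all Dehn fillings of $A_j$ except one are rational homology spheres.
Each filling has a block decomposition of size $n_j$ with fewer pants blocks than $M$.

At most one of the fillings $A_j(h)$ has $b_1>0$.
Indeed, suppose that $A_1(h)$ and $A_2(h)$ both do.
For $j=1,2$ there is then a class $\alpha_j\in H^1(A_j;\Q)$ with $\alpha_j(h)=0$ and $\alpha_j(c_j)=(-1)^j$.
These extend over $Q$ to a class vanishing on $h$ and $c_3$, and then by zero over $A_3$.
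The result is a non-zero element of $H^1(M;\Q)$, which is absurd.
After renumbering, we may assume that $A_1(h)$ and $A_2(h)$ are rational homology spheres.

For $j=1,2$, the restriction of $\varphi$ to $A_j$ induces a homomorphism $\varphi_j\colon\pi_1(A_j(h))\to\Gamma$.
By induction, $w(\varphi_j)\le\pi n_j$.
Put
\[
I=\{i\mid p_i\circ\varphi\neq1\ \text{ and }\ p_i\circ\varphi_1=p_i\circ\varphi_2=1\}.
\]
Let $q\colon\Gamma\to\Gamma$ be the endomorphism which fixes $\pi_1(N_i)$ for $i\in I$ and kills the other factors.

For $j=1,2$, the image of $q\circ\varphi_j$ lies in the kernel of $\Gamma\to\prod_i\pi_1(N_i)$.
This kernel is free by the Kurosh subgroup theorem.
Since $b_1(A_j(h))=0$, it follows that $q\circ\varphi_j$ is trivial.
Thus $q\circ\varphi$ kills $h$, $c_1$ and $c_2$.
It therefore kills $\pi_1(Q)$, and in particular $\pi_1(T_3)$.

Choose a filling $M_3$ of $A_3$ which is a rational homology sphere.
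The restriction of $q\circ\varphi$ to $A_3$ induces $\varphi_3\colon\pi_1(M_3)\to\Gamma$, and $w(\varphi_3)\le\pi n_3$ by induction.
For $i\in I$, the homomorphism $p_i\circ\varphi=p_i\circ q\circ\varphi$ is non-trivial, but it is trivial on $A_1$, $A_2$ and $Q$.
These three pieces and $A_3$ generate $\pi_1(M)$, so $p_i\circ\varphi_3\ne1$.
Consequently
\[
w(\varphi)\le w(\varphi_1)+w(\varphi_2)+w(\varphi_3)\le\pi n.
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:alive}]
Wherever two cell blocks are adjacent, insert a collar $T^2\times[0,1]$ between them.
Call the collars, solid tori and pants blocks \emph{Seifert blocks}.
Let $X$ be the union of the Seifert blocks and of the $2$-skeleta of the cell blocks.
Then $\pi_1(X)=\pi_1(M)$.
Fix $\varepsilon>0$ and the corresponding space $Y$.
We shall construct a $\varphi$-equivariant map $\tilde f\colon\widetilde X\to\widetilde Y$.

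We begin by assigning, equivariantly, a convex subset of $\widetilde Y$ to each component of the preimage of a torus or of a Seifert block.
Let $\widetilde T$ be a component of the preimage of a torus, with stabilizer $S$.
The group $\varphi(S)$ is finitely generated and abelian.
If it is non-trivial, put $D(\widetilde T)=\Min(\varphi(S))$.
Otherwise let $D(\widetilde T)$ be a point, taking the same point for the two ends of a lifted collar.

Now let $\widetilde B$ be a component of the preimage of a Seifert block $B$.
If $B$ is a solid torus or a collar, then $\widetilde B$ has the same stabilizer as each of its boundary components $\widetilde T$, and we put $D(\widetilde B)=D(\widetilde T)$.
If $B$ is a pants block, its fiber gives a central element $h$ of the stabilizer of $\widetilde B$, and $\varphi(h)\ne1$ by assumption.
We put $D(\widetilde B)=\Min(\varphi(h))$.
Since $h$ stabilizes every boundary component $\widetilde T$ of $\widetilde B$, we again have $D(\widetilde T)\subset D(\widetilde B)$.
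In all cases, $D(\widetilde B)$ is invariant under the image of the stabilizer of $\widetilde B$.

Define $\tilde f$ equivariantly on the lifted vertices of the cell blocks, sending those on $\widetilde T$ into $D(\widetilde T)$.
Send the edges to geodesics.
By convexity, the edges in $\widetilde T$ go into $D(\widetilde T)$.
For a $2$-cell which does not lie in a torus, the image of its boundary is a closed geodesic polygon with $m$ sides.
If $m\ge3$, we extend $\tilde f$ over the cell into a fan of $m-2$ filled triangles.
If $m\le2$, we extend it into the segment or point which contains the polygon.

The sets $D(\,\cdot\,)$ are contractible.
So we can extend $\tilde f$ equivariantly, first over each $\widetilde T$ with values in $D(\widetilde T)$, and then over each $\widetilde B$ with values in $D(\widetilde B)$.
The quotient map $f\colon X\to Y$ induces $\varphi$ up to conjugation.

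Each $D(\widetilde B)$ is a point or is contained in $\Min(g)$ for some $g\ne1$.
By Lemma~\ref{lem:min}, the image of a Seifert block either misses $H$ or lies in a point or a closed geodesic.
Hence $f(X)\cap H$ is covered by $n$ filled triangles and finitely many geodesic segments.
Lemma~\ref{lem:filling} gives $w(\varphi)\le\pi n+2r\varepsilon$.
Neither $w(\varphi)$ nor $n$ depends on $\varepsilon$, so the claim follows.
\end{proof}

To deduce the theorem, we need a result of J{\o}rgensen and Thurston~\cite{Thu79}, in the form proved by Kobayashi and Rieck~\cite{KoRi11}.
There is a constant $C_0$ with the following property.
For every complete orientable hyperbolic $3$-manifold of finite volume $v$, one can remove neighborhoods of the cusps and of finitely many disjoint simple closed geodesics so that the remaining compact manifold has a triangulation with at most $C_0v$ tetrahedra.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
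Let $N_1,\dots,N_r$ be the prime summands of $N$ with positive volume.
They are aspherical.
Composing the given epimorphism with $\pi_1(N)\to\Gamma$, we obtain $\varphi\colon\pi_1(M)\twoheadrightarrow\Gamma$ with $w(\varphi)=\vol(N)$.

Write $M=M_1\sharp\cdots\sharp M_k$ with $M_l$ prime.
Each $M_l$ is a rational homology sphere.
If $p_i\circ\varphi$ is non-trivial, then it is non-trivial on some free factor $\pi_1(M_l)$.
Thus
\[
w(\varphi)\le\sum_lw(\varphi|_{\pi_1(M_l)}).
\]

By geometrization, $M_l$ splits along tori into Seifert manifolds and hyperbolic pieces.
A Seifert manifold splits further along vertical tori into solid tori, pants blocks, and orientable circle bundles over the M\"obius band.
The last manifold also fibers over a disk with two exceptional fibers, so it is the union of a pants block and two solid tori.
A hyperbolic piece of volume $v$ is the union of solid tori and of a cell block with at most $4C_0v$ triangles.
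Hence $M_l$ has a block decomposition of size at most $4C_0\vol(M_l)$.
Proposition~\ref{prop:blocks} now gives
\[
\vol(N)=w(\varphi)\le4\pi C_0\sum_l\vol(M_l)=4\pi C_0\vol(M),
\]
and we may take $C=4\pi C_0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Links and symmetric unions}
\label{sec:links}

An epimorphism $G^\orb(L)\twoheadrightarrow G^\orb(L')$ which commutes with $\nu$ restricts to an epimorphism between the kernels of $\nu$,
\begin{equation}
\label{eq:covers}
\pi_1(\Sigma_2(L))\twoheadrightarrow\pi_1(\Sigma_2(L')).
\end{equation}
This passage to branched covers is used for symmetric unions in \cite{BKN25a}.
Recall also that $\det L\ne0$ if and only if $b_1(\Sigma_2(L))=0$.

\begin{proof}[Proof of Corollary~\ref{cor:links}]
The first assertion is Theorem~\ref{thm:main} applied to \eqref{eq:covers}.
By \cite[Theorem~3.3]{Lam00}, the $\pi$-orbifold group of a symmetric union maps onto that of its partial knot, sending meridians to meridians.
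Since every knot has non-zero determinant, the second assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:twist}]
Shrinking each of the $t$ disks to a point turns the diagram into a $4$-valent graph in the projection sphere $S$.
This graph is connected, because a split link has determinant zero.
It therefore has $t+2$ faces, all of them disks, with $4t$ corners in total.

Thicken the $t$ disks to balls containing the rational tangles, and let $\Omega$ be the complement of their interiors in $S^3$.
Then $\Omega$ has the following cell structure.
\begin{itemize}
\item The vertices are the $4t$ endpoints of the tangles.
\item The edges are the arcs of $L\cap\Omega$ and the arcs into which the vertices cut $S\cap\partial\Omega$.
\item The $2$-cells are the hemispheres of $\partial\Omega$ and the truncated faces of the graph.
\item The two $3$-cells lie above and below $S$.
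\end{itemize}
A face with $m$ corners gives a $2$-cell with $2m$ sides.

The branch locus lies in the $1$-skeleton, so this cell structure lifts to the $2$-fold branched cover $\widehat\Omega$ of $\Omega$.
Each $2$-cell has two lifts.
The balls lift to solid tori, because the tangles are rational.
Thus $\Sigma_2(L)$ has a block decomposition with the single cell block $\widehat\Omega$, and its size is
\[
2\sum_{\text{faces}}(2m-2)=2\bigl(8t-2(t+2)\bigr)=12t-8.
\]
As in the proof of Theorem~\ref{thm:main}, the epimorphism \eqref{eq:covers} gives a homomorphism of weight $V(L')$.
Proposition~\ref{prop:blocks} completes the proof.
\end{proof}

\begin{remark}
Let $K$ be a symmetric union.
In Theorem~\ref{thm:twist} one may use any diagram of $K$, not necessarily a symmetric one.
So a single diagram bounds $V(K_D)$ for the partial knots $K_D$ of all symmetric union presentations of $K$, however many twist regions these presentations have.
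\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Links of determinant zero}
\label{sec:zero}

We conclude by showing that some homological hypothesis is necessary.

\begin{proposition}
\label{prop:zero}
The trivial link $U_3$ with three components has $V(U_3)=0$, and it $\pi$-dominates links $L'$ with $V(L')$ arbitrarily large.
\end{proposition}

\begin{proof}
The manifold $\Sigma_2(U_3)$ is the connected sum of two copies of $S^1\times S^2$, so $V(U_3)=0$.
The group $G^\orb(U_3)$ is the free product of three groups of order two, generated by meridians.
Hence $U_3$ $\pi$-dominates every link with a $3$-bridge presentation.

By Birman and Hilden~\cite{BiHi75}, every closed $3$-manifold with a Heegaard splitting of genus two is the $2$-fold branched cover of such a link.
These manifolds include all Dehn fillings of $2$-bridge knot exteriors.
Hyperbolic $2$-bridge knots have unbounded volume by \cite{Lac04}, and the volumes of long fillings converge to the volume of the cusped manifold~\cite{Thu79}.
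Therefore $V(L')$ is unbounded.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AgLi12}
I.~Agol and Y.~Liu, \emph{Presentation length and Simon's conjecture}, J. Amer. Math. Soc. \textbf{25} (2012), 151--187.

\bibitem{BiHi75}
J.~S. Birman and H.~M. Hilden, \emph{Heegaard splittings of branched coverings of $S^3$}, Trans. Amer. Math. Soc. \textbf{213} (1975), 315--352.

\bibitem{BKN25a}
M.~Boileau, T.~Kitano and Y.~Nozaki, \emph{On the genera of symmetric unions of knots}, Canad. J. Math., published online (2025).

\bibitem{BKN25b}
M.~Boileau, T.~Kitano and Y.~Nozaki, \emph{A preorder on the set of links with applications to symmetric unions}, arXiv:2510.12372.

\bibitem{BKN26}
M.~Boileau, T.~Kitano and Y.~Nozaki, \emph{A ribbon knot which is not a symmetric union}, arXiv:2606.02968.

\bibitem{BrHa99}
M.~R. Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

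\bibitem{Coo99}
D.~Cooper, \emph{The volume of a closed hyperbolic $3$-manifold is bounded by $\pi$ times the length of any presentation of its fundamental group}, Proc. Amer. Math. Soc. \textbf{127} (1999), 941--942.

\bibitem{Fed69}
H.~Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem{Gro82}
M.~Gromov, \emph{Volume and bounded cohomology}, Publ. Math. IH\'ES \textbf{56} (1982), 5--99.

\bibitem{How82}
J.~Howie, \emph{On locally indicable groups}, Math. Z. \textbf{180} (1982), 445--461.

\bibitem{KoRi11}
T.~Kobayashi and Y.~Rieck, \emph{A linear bound on the tetrahedral number of manifolds of bounded volume (after J{\o}rgensen and Thurston)}, Contemp. Math. \textbf{560} (2011), 27--42.

\bibitem{Lac04}
M.~Lackenby, \emph{The volume of hyperbolic alternating link complements}, Proc. London Math. Soc. \textbf{88} (2004), 204--224.

\bibitem{Lam00}
C.~Lamm, \emph{Symmetric unions and ribbon knots}, Osaka J. Math. \textbf{37} (2000), 537--550.

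\bibitem{Lee95}
B.~Leeb, \emph{$3$-manifolds with(out) metrics of nonpositive curvature}, Invent. Math. \textbf{122} (1995), 277--289.

\bibitem{SiWh06}
D.~S. Silver and W.~Whitten, \emph{Knot group epimorphisms}, J. Knot Theory Ramifications \textbf{15} (2006), 153--166.

\bibitem{Som81}
T.~Soma, \emph{The Gromov invariant of links}, Invent. Math. \textbf{64} (1981), 445--454.

\bibitem{Thu79}
W.~P. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.

\end{thebibliography}

\end{document}
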